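\documentclass[twocolumn,prl,aps]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}

\begin{document}
\title{Universality and Duality in Weakly Coupled Two-Dimensional Quantum Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that pure gravity is stable under arbitrary weak local interactions. Random planar quadrangulations with $n$ faces are weighted by any finite-range action, which may involve both the lattice and spins living on it. At small coupling, the partition function behaves as $C\rho^n n^{-5/2}$. The lattice, with distances scaled by $n^{-1/4}$, converges to the Brownian sphere, i.e., to Liouville quantum gravity with $\gamma=\sqrt{8/3}$. No exact solvability is assumed. When these surfaces are allowed to touch, they display the string exponent $1/3$ predicted by Liouville duality.
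\end{abstract}
\maketitle

\textit{Introduction.} Lattice models of two-dimensional quantum gravity rest on a hypothesis of universality. Polyakov's sum over surfaces \cite{Pol} is replaced by a sum over planar maps, and the continuum limit should remember nothing of the lattice action except the central charge of its massless matter. That charge fixes a parameter $\gamma$, from which the exponents follow by the formulae of Knizhnik, Polyakov and Zamolodchikov (KPZ) \cite{KPZ}. Duplantier and Sheffield \cite{DS} proved the KPZ relation for the Liouville measure with any $\gamma<2$, and interpreted the values $\gamma>2$ through the duality $\gamma\gamma'=4$. To bring their theorem to bear on a lattice model, one must know that the model has Liouville gravity as its limit, and with which $\gamma$.

The basic case of the hypothesis concerns matter with a short correlation length. Whatever its action, such matter should leave \textit{pure gravity} unchanged, with $\gamma^2=8/3$ and string susceptibility $\gamma_{\rm str}=1-4/\gamma^2=-1/2$. For uniform maps this exponent goes back to Tutte \cite{Tut}. Le Gall and Miermont \cite{LGM} showed that the scaling limit is the Brownian sphere, which Miller and Sheffield \cite{MS} identified with the $\sqrt{8/3}$-Liouville sphere. Weights depending on single face degrees are also understood \cite{LGM,Mar}. So are the exponents of the nearest-neighbour Ising model \cite{Kaz,AMS} and, very recently, the limits of tree-weighted and critical Fortuin--Kasteleyn maps \cite{HY,OAI}. Each of these results starts from an exact solution or a bijection, which a generic perturbation destroys. Curien and Le Gall \cite{CLG} and Leh\'ericy \cite{Leh} treat local changes of the \textit{distance}, but keep the uniform law. Gibbs measures and pattern counts on maps were studied in \cite{Mal,DHW}. We know of no earlier scaling limit that covers all small finite-range changes of the action.

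This Letter establishes one. A positive high-temperature expansion turns the model into stuffed maps in the sense of Borot \cite{Bor}, whose self-consistent face weights resemble those of loop-model gaskets \cite{BBG}. A giant component emerges, as in \cite{BFSS}. The main task is to compare its graph metric with the metric of the whole surface. The use of subadditivity for such a comparison comes from \cite{CLG}. The skeleton decomposition used there is not available for our faces of unbounded degree, and we replace it by a loss of memory property of the slices of \cite{BG}.

\textit{Model and result.} Let $Q$ be a rooted planar quadrangulation with $n$ faces, called squares. Multiple edges are allowed. The squares carry i.i.d.\ spins $\sigma$ with values in any probability space. Fix a range $r\geq1$. For a square $f$, let $E_f$ be the set of edges of the squares at dual distance less than $r$ from $f$. Let $\mathcal N_f$ consist of the squares incident to $E_f$, glued along $E_f$ only, with $f$ distinguished. An \textit{interaction} is any measurable real function $V$ of $\mathcal N_f$ and its spins, invariant under orientation-preserving isomorphisms. Put
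\begin{equation}
Z_n=\sum_Q\ \E_\sigma\exp\sum_f V(\mathcal N_f,\sigma).
\label{Z}
\end{equation}
Let $Q_n$ be sampled proportionally to its term in (\ref{Z}), and let $d_Q$ be its graph distance. This covers Ising, Potts and $O(N)$ spins with any finite-range couplings and fields, as well as purely geometric actions.

\textbf{Theorem.} \textit{For every $r$ there is $\beta>0$ such that, whenever $\sup|V|\leq\beta$, there are constants $C,\rho,c>0$ for which}
\begin{equation}
Z_n\sim C\rho^n n^{-5/2},
\label{main}
\end{equation}
\textit{and $(Q_n,c\,n^{-1/4}d_Q)$ converges in law to the Brownian sphere in the Gromov--Hausdorff topology.}

We use standard facts on critical branching processes and singularity analysis \cite{FS}, and the following theorem of Marzouk \cite{Mar}. Take a uniform bipartite planar map with prescribed face degrees $2k_i$. Suppose that $\sigma_n^2=\sum k_i(k_i-1)\to\infty$ and $\max k_i=o(\sigma_n)$. Then its vertex set, with the uniform measure and the graph distance multiplied by $(3/2\sigma_n)^{1/2}$, converges in law to the Brownian sphere in the Gromov--Hausdorff--Prokhorov topology. The limit is homeomorphic to $S^2$ \cite{LGP}, and its measure has full support.

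Below, $C$ and $c$ vary from line to line. An event holds \textit{with overwhelming probability} (w.o.p.) at scale $K$ if it fails with probability $O(K^{-b})$ for every $b$. Scales related by fixed powers give the same notion. Integer parts are omitted.

\textit{Tiles and cores.} Adding a constant to $V$ only changes $\rho$. We may thus write $e^V=1+v$ with $0\leq v\leq e^{2\beta}-1$. Expanding $\prod_f(1+v_f)$ turns (\ref{Z}) into a sum, with nonnegative weights, over quadrangulations with a set of marked squares. Call an edge \textit{bound} if it lies in $E_f$ for a marked $f$, and \textit{free} otherwise.

Cutting along the free edges produces \textit{tiles}. A tile is a surface of genus zero whose boundaries are disjoint simple cycles of even length. It contains $\mathcal N_f$ for each of its marked squares, and distinct tiles carry independent spins. The weight therefore factorizes over the tiles, each contributing $\E_\sigma\prod v_f$. Conversely, any gluing of tiles into a sphere is a marked quadrangulation with exactly these tiles.

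An unmarked tile is one square, of weight $1$. A marked tile with $s$ squares has at least $s/C_r$ marks, and there are at most $C^s$ rooted tiles with $s$ squares. Hence
\begin{equation}
\sum_{\text{marked, rooted, }s\text{ squares}}\text{weight}\ \leq\ \eta^s,
\label{tiles}
\end{equation}
where $\eta\to0$ as $\beta\to0$.

A \textit{core} is a connected component of the graph of free edges. Cores and tiles are incident along a tree. Each face of a core is filled by a \textit{patch}, i.e., a tile with one distinguished boundary whose other boundaries are filled by discs. A \textit{disc} is in turn a bipartite map with an outer face, whose inner faces are filled by patches.

Give each square a weight $g$. Let $q_k$ and $W_k$ be the generating functions of patches and of discs with a rooted boundary of length $2k$. Then
\begin{equation}
q_k=g\,\delta_{k,2}+\Phi_k(g,W),
\label{q}
\end{equation}
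where $\Phi_k$ sums over marked tiles, with a factor $W_l$ for each other boundary of length $2l$. Put $a_k=\binom{2k-1}{k}$ and $\phi_q(x)=x-\sum_k a_kq_kx^k$. The enumeration of bipartite maps with face weights $q_k$ \cite{BDG,BG} gives
\begin{gather}
\phi_q(R)=1,\qquad W_l=\Psi_l(R,q),\label{R}\\
\Psi_l(R,q):=\binom{2l}{l}\int_0^R l\,x^{l-1}\bigl(1-\phi_q(x)\bigr)\,dx.\nonumber
\end{gather}
(The usual formula is $W_l=\binom{2l}{l}\int_0^Rx^l\phi_q'(x)dx$; we have integrated by parts.) Equations (\ref{q}) and (\ref{R}) determine $R,q,W$ as formal series in $g$. Note that $\partial_R\Psi=0$ when $\phi_q(R)=1$.

\textit{String susceptibility.} We solve these equations with $R$ as the parameter, in the annulus $1/2<|R|<3$. Use the norms $\|q\|=\sum100^k|q_k|$ and $\|W\|=\sup100^{-l}|W_l|$. The map $\Psi$ is analytic and bounded on bounded sets. A tile with $s$ squares has total boundary length at most $4s$. So by (\ref{tiles}), $\Phi$ is analytic on any fixed ball for small $\eta$, and tends to $0$ there together with its derivatives.

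Given $R$ and $\|p\|\leq1$, set
$$g=g_0(R)-\frac{\sum_ka_kp_kR^k}{3R^2},\qquad g_0(R)=\frac{R-1}{3R^2},$$
and $q_k=g\delta_{k,2}+p_k$. For small $\eta$ the map $p\mapsto\Phi(g,\Psi(R,q))$ is a contraction of the unit ball. Its fixed point gives analytic functions $g(R)$, $q(R)$, $W(R)$. They solve (\ref{q}) and (\ref{R}), satisfy $g(1)=0$, and are uniformly close to those of the model $V=0$.

The function $g_0$ maps $|R-1|<1$ conformally onto $\mathbb C\setminus[1/12,\infty)$, with a simple critical point at $R=2$. Hence $g$ has a simple real critical point $R_c$ near $2$. Put $g_c=g(R_c)$. Apply Rouch\'e's theorem away from $R_c$, and write $g_c-g$ as the square of a local coordinate near $R_c$. This continues the inverse $R(g)$ to a disc of radius larger than $g_c$, slit along $[g_c,\infty)$, with
\begin{equation}
R(g)=R_c-c\sqrt{1-g/g_c}+\cdots .
\label{sqrt}
\end{equation}

Differentiating in $R$ at $R_c$ gives $W'=\Psi_qq'$ and $q'=\Phi_W\Psi_qq'$. For small $\eta$ we have $\|\Phi_W\Psi_q\|\leq1/2$, so $q'=W'=0$. Differentiating $\phi_q(R)=1$ then gives $\phi_q'(R_c)=0$. Thus $q$ and $W$ have no square-root term in $g$, and the transfer theorem yields
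\begin{equation}
\|[g^m]q\|+\|[g^m]W\|\leq Cg_c^{-m}m^{-5/2}.
\label{tail}
\end{equation}

Decomposing along the tile of the root square, $Z(g)=\sum Z_ng^n$ equals $gW_2$ plus a small analytic function of $(g,W)$. It has no square-root term either. Its coefficient of $(1-g/g_c)^{3/2}$ is close to the nonzero value found by Tutte. This proves (\ref{main}). \textbf{QED}

\textit{Slices.} From now on $g=g_c$ and $R=R_c$. Since $\phi_q(R)=1$ and $\phi_q'(R)=0$, the numbers
$$\nu(0)=1/R,\qquad \nu(k)=a_kq_kR^{k-1}$$
form a probability law with mean one and exponential tails. Also $\nu(2)>0$.

A \textit{word} is a finite path with steps $\pm1$. Its points are \textit{corners}, and their heights are \textit{labels}. Its down steps are \textit{nodes}, labelled by their upper ends. Each node is independently closed with probability $\nu(0)$. With probability $\nu(k)$ it is instead replaced by a uniform word with $k$ down steps (its children) and $k-1$ up steps. The node and this word then bound a $2k$-gon, which we fill with a patch sampled proportionally to its weight. The process stops almost surely. We write $\Pp$ for its law.

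The descendants of one node form a \textit{slice}. Those of all nodes of an initial word form a \textit{forest}. In the final word, identify two corners if they have the same label and the word does not go lower between them, and glue the steps accordingly. The forest is \textit{cyclic} if the word is read around a circle, and \textit{linear} otherwise.

The slice bijection \cite{BDG,BG} states the following for the cyclic forest with initial word $(0,-1,0)$, when its node is not closed. It produces each core with filled faces, a marked edge and a marked vertex (the \textit{origin}) exactly once, with probability $R^{-1}$ times the weight. Labels are core distances to the origin, up to an additive constant. Nodes correspond to edges, and closed nodes to the other vertices.

A \textit{path} in a forest consists of three kinds of moves:
\begin{itemize}
\item a \textit{slide} between identified corners, of cost $0$;
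\item a \textit{step} along the word, of cost $1$;
\item a \textit{jump} between two corners of a polygon, whose cost is their distance in its patch.
\end{itemize}
A jump costs at least $1$, since a patch has a simple boundary. The least cost between two core vertices is their distance $d_Q$. It is at most their core distance $d$.

For a corner $y$, let $y[a]$ be the first corner at or after $y$ with label $a$. As $a$ decreases from the label of $y$, these corners form a path of unit speed, the \textit{descent} from $y$. Reading the word leftwards gives the same vertices, when they exist.

To \textit{explore to level} $a$, examine every node whose label, and those of its ancestors, exceed $a$. Let $\F_a$ be the resulting information and $w_a$ the resulting word. The unexamined nodes of $w_a$ form the \textit{frontier}. Given $\F_a$, they carry independent slices. These make up a forest $F_a$, whose initial word is the part of $w_a$ at or below $a$. A frontier slice meets the rest only at labels at most $a$. So a path that starts on the initial word, and stays above $a$ before its last move, is visible in $\F_a$.

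We collect four estimates.

(i) A slice has more than $s$ nodes with probability $O(s^{-1/2})$. Its generation $j$ is nonempty with probability $O(1/j)$, and has a size with second moment $O(j)$. Expected sums over generation $j$, or over a frontier, are expectations for a random walk $S_j$ (the many-to-one formula). This walk has exponential tails. It is symmetric, by reversal and reflection of words, and aperiodic, since $\nu(2)>0$. In particular, the frontier of one slice has at most one node on average.

(ii) In polynomially many slices, the following holds w.o.p.\ at scale $K$. All polygons have degree at most $\log^2K$. The first $K$ generations move the labels by at most $K^{0.6}$. A slice with at most $s$ nodes, $s$ being polynomial in $K$, moves them by at most $s^{1/4}K^{0.01}$. This follows from union bounds and (i), since such a slice has height at most $s^{1/2}K^{0.005}$ w.o.p.\ \cite{ADJ}.

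(iii) The probability $u(K)$ that a slice started at $0$ reaches $-K$ satisfies $u(K)\asymp K^{-2}$. The lower bound is the second moment method for the nodes of generation $K^2$ with label at most $-K$. For the upper bound, choose $\theta$ so that $S$ reaches $-K$ within $\theta K^2$ steps with probability at most $1/10$. Discard the events that generation $\theta K^2$ is nonempty, or that the frontier at level $-K$ goes below $-2K$. This gives $u(3K)\leq CK^{-2}+u(K)/10$, so $K^2u(K)$ is bounded.

(iv) Uniformly in $p$, the probability that $p$ slices contain exactly $s\geq1$ squares is at most $C/s$. Indeed, it is the coefficient of $z^s$ in $(R(g_cz)/R_c)^p$. By (\ref{sqrt}) and the positivity of the coefficients of $R(g)$, this function is bounded by $1$ in a $\Delta$-domain independent of $p$. The transfer theorem then applies uniformly.

\textit{Condensation.} Say that a filled core belongs to $\mathcal G$ if each of its faces holds fewer than $n^{0.9}$ squares. We show that the marked quadrangulation $Q_n$ has such a core with probability tending to one. It is then unique.

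Count configurations without a root, with their symmetry factors and the factor $g_c^n$. Their total weight is $g_c^nZ_n/4n\asymp n^{-7/2}$. Let $Y$, $N$ and $N_0$ be the numbers of squares, core edges and core vertices generated by one slice. Configurations with a distinguished core in a set $E$ have weight
\begin{equation}
R\,\E\bigl[1_E\,1_{Y=n}/(NN_0)\bigr].
\label{weight}
\end{equation}

In depth-first order, the offspring numbers $k_v$ and patch sizes $Y_v$ of the nodes are an initial segment of an i.i.d.\ sequence. By (\ref{tail}), $\Pp(k_v=k,Y_v=m)\leq C2^{-k}m^{-5/2}$ for $m\geq1$. Put $\mu=\E Y_v$. Bernstein's inequality shows that w.o.p., for $N\leq2n$:
\begin{itemize}
\item the patches smaller than $n^{0.9}$ hold $\mu N+O(n^{0.99})$ squares in all;
\item $N_0\geq N/\log^3n$;
\item if $N\geq\sqrt n$, both $N_0/N$ and $\sum k_v(k_v-1)/N$ are within $o(1)$ of positive constants.
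\end{itemize}

The tree of cores and tiles has a centroid, from which every hanging part has at most $n/2$ squares. Suppose first that it is a tile. By (\ref{tiles}) we may assume that it has at most $\log^2n$ squares. Two of its discs then hold at least $n/\log^3n$ squares each. Use (\ref{tail}) pointwise for one disc and sum it for the other. The weight of this case is $n^{-4+o(1)}$.

Suppose next that the centroid is a core outside $\mathcal G$. We use the cycle lemma and the bound $\sup_x\Pp(k_1+\cdots+k_N=x)\leq CN^{-1/2}$. The probability of $N$ nodes, $Y=n$ and one patch of size at least $n^{0.9}$ is at most $CN^{-1/2}n^{-2.25}$. If $N<n^{0.9}$ there must be two such patches, which has probability at most $CN^{1/2}n^{-3.6}$. In (\ref{weight}), sum the first bound over $N\geq n^{0.9}$ and the second over $N<n^{0.9}$. The result is $n^{-3.6+o(1)}=o(n^{-7/2})$, as required.

On $\mathcal G\cap\{Y=n\}$, w.o.p.\ both $N/n$ and $N_0/n$ are within $o(1)$ of positive constants. Thus (\ref{weight}) gives
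\begin{equation}
\Pp(\mathcal G,\,Y=n)\asymp n^{-3/2}.
\label{cond}
\end{equation}
It also shows that the giant core of $Q_n$, with a uniform edge and vertex, is within $o(1)$ in total variation of $\Pp_n:=\Pp(\,\cdot\mid\mathcal G,Y=n)$. We work under $\Pp_n$. Events that hold w.o.p.\ under $\Pp$ still do so under $\Pp_n$. Given its face degrees the core is uniform. By Marzouk's theorem, \textit{the core with the metric $n^{-1/4}d$ converges to a constant multiple of the Brownian sphere.}

The patches are metrically negligible. Patches with a distinguished patch nested $j$ levels inside have generating function $(\Phi_W\Psi_q)^jq$, of norm $O(2^{-j})$. So w.o.p.\ the nesting depth is at most $\log^2n$. By (\ref{tiles}), (ii) and (\ref{weight}), w.o.p.\ every tile has at most $\log^2n$ squares, and every core with $N'$ edges has diameter $O(N'^{1/4}n^{0.01})$. Hence every vertex of $Q_n$ is within $n^{0.24}$ of the giant core.

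Finally, there is a constant $A$ such that w.o.p.
\begin{equation}
d\leq A\,d_Q+\log^2n
\label{peierls}
\end{equation}
on the core. Join two vertices by a shortest chain of faces in which consecutive faces share a vertex. Let their degrees be $2k_1,\dots,2k_j$. The faces are distinct, $j\leq d_Q$, and $d\leq\sum k_i$. Split each shared vertex so as to merge the faces into one. This leaves a disc of boundary length $2\sum k_i$, and the operation is reversible given one corner in each face.

Since $W_l\leq C12^l$, the configurations having a chain with $\sum k_i\geq Aj+\log^2n$ have weight at most
$$C\sum_{j\geq1}2^{-Aj-\log^2n}\Bigl(\sum_k2k\,q_k24^k\Bigr)^j.$$
For large $A$ this is smaller than any power of $1/n$, which proves (\ref{peierls}).

It remains to prove that $d_Q$ is asymptotically a constant multiple of $d$.

\textit{Loss of memory.} The frontier nodes at level $a$ do not all have label $a$, so different frontiers have different laws. We show that this is soon forgotten. For a scale $K$ put
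$$m_K=K^{2.1},\qquad L=K^{0.95}.$$
Take a corner $y$ of an initial word with labels in $[-K^{0.01},0]$, and the $m_K$ nearest nodes on each side of it. A descendant in generation $K$ is \textit{large} if its slice has more than $K^{3.6}$ nodes. The \textit{record} of each of the $2m_K$ nodes is the list of its large descendants, with their labels and filled slices.

Let $\pi=O(K^{-1.8})$ be the probability of being large. A record has $O(K\pi^2)$ pairs of entries on average. Up to an error of this order in total variation, it is therefore empty or has one entry. For a node with label $b$, that entry is distributed as the law of $b+S_K$ times the law of a slice restricted to large ones. The laws of $b+S_K$ and $S_K$ differ by $O(|b|/\sqrt K)$. So the joint law of the records differs from that of the \textit{flat} case, where all the nodes have label $0$, by
\begin{equation}
O\bigl(m_K(K\pi^2+\pi K^{-0.49})\bigr)=O(K^{-0.19}).
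\label{tv}
\end{equation}

Write the words of the large slices one after another. Let $\mathcal B$ be the complex that they form when we keep the steps, jumps and slides within each of them, and keep the slides between different ones only at labels at most $-L$. By (ii), w.o.p.\ all labels outside the large slices lie in $(-L,L)$. On this event, every path in $\mathcal B$ is a path in the forest, and the descents below $-L$ lie in $\mathcal B$.

Let $T_K$ be the least cost in $\mathcal B$ from $y[-L]$ to $y[-K+1]$, among paths with labels above $-K$. Here both corners are located in the concatenated word, to the right of $y$. Set $T_K=K$ if this cost is undefined or exceeds $K$. Then $T_K$ is a function of the records, so (\ref{tv}) applies to it. Put $v_K=\E T_K/K$ in the flat case.

\textit{The time constant.} Let $K^4\leq K'\leq K^{16}$. Consider a forest with at most $K'^3$ initial nodes and initial labels in $[-K^{0.01},0]$. We claim that w.o.p.\ the following holds for all $-K'\leq b\leq a\leq0$ and all corners $y$ of $w_a$ with label $a$.

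\textit{If the word reaches $b$ on both sides of $y$ (in the cyclic case, if it reaches $b$), then $y$ is joined to $y[b]$ at a cost of at most}
\begin{equation}
(v_K+3K^{-1/20})(a-b)+2K'/K.
\label{lln}
\end{equation}
\textit{The path stays at labels at least $b$, and uses only the descent from $y$ and moves in $F_a$.}

By (i) and a union bound, it suffices to fix $a$, $b$ and, given $\F_a$, the corner $y$. Consider the levels $a_i=a-iK$. Let $X_i\leq K$ be one plus the least cost from $y[a_i]$ to $y[a_{i+1}+1]$, along the descent or in $F_{a_i}$, at labels above $a_{i+1}$. This variable is $\F_{a_{i+1}}$-measurable.

Call $i$ \textit{full} if the frontier at $a_i$ has $m_K$ nodes on each side of $y$, or $2m_K$ nodes in the cyclic case. By (ii), we may assume that its labels are within $K^{0.01}$ of $a_i$. For full $i$, w.o.p.\ $X_i\leq L+1+T_K$, with $T_K$ computed in $F_{a_i}$. Hence (\ref{tv}) gives
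$$\E[X_i\mid\F_{a_i}]\leq K(v_K+3K^{-1/20}).$$
By Azuma's inequality, w.o.p.\ the sum of $X_i$ over the full $i$ exceeds the sum of these bounds by at most $\sqrt{KK'}\log K$.

If $i$ is not full, one side of $y$ (or the whole cyclic frontier) has fewer than $2m_K$ nodes. By (i) and (ii), with conditional probability at least $c$, all their slices have at most $m_K^2$ nodes and do not reach $a_i-K^2$. So w.o.p.\ at most $\log^2K$ such levels, spaced $K^2$ apart, occur on either side before that side dies out. The non-full indices above $b$, together with the last incomplete block, therefore cost at most $K^3$. This proves (\ref{lln}).

Now apply (\ref{lln}) to the flat forest at scale $K'$, from level $-L'=-K'^{0.95}$ down to $-K'+1$. By (iii), both sides reach $-K'$ w.o.p. The frontier nodes at level $-L'$ lie in large slices of scale $K'$, so the path lies in the complex $\mathcal B$ of that scale. Hence w.o.p.
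\begin{equation}
T_{K'}/K'\leq v_K+CK^{-1/20}.
\label{sub}
\end{equation}
Take expectations and iterate along $K,K^4,K^{16},\dots$. The errors are summable, so $\limsup v_{K'}\leq v_K+CK^{-1/20}$. Thus $v_K$ has a limit $\kappa\in[0,1]$. The upper bound (\ref{sub}), the convergence of the means and (\ref{tv}) give
\begin{equation}
T_K/K\longrightarrow\kappa\quad\text{in probability},
\label{kappa}
\end{equation}
uniformly over initial words with labels in $[-K^{0.01},0]$.

\textit{Absence of shortcuts.} Fix $M$ and $\tau>0$. Consider a linear forest with at most $MK^2$ initial nodes and initial labels in $[-\log^2K,0]$. A \textit{shortcut} is a path from the initial word to a label at most $-K$, of cost at most $(\kappa-\tau)K$. We claim that, uniformly over such forests,
\begin{equation}
\Pp(\text{there is a shortcut})\longrightarrow0.
\label{short}
\end{equation}

Call \textit{gaps} the positions between initial nodes, including the two ends. The \textit{grid} consists of every $\theta K^2$-th gap and the two ends. Put $\varepsilon=\tau/8$. By (iii), except with probability $C(M+1)\theta\varepsilon^{-4}$, at most one slice between two consecutive grid gaps reaches $-\varepsilon K$. The descent from any gap then merges by level $-\varepsilon K$ with the descent from a grid gap.

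Let $K_1=\Lambda K$. Except with probability $CM/\Lambda^2$, the forest does not reach $-K_1+1$. We fix $\theta$ small and $\Lambda$ large, and assume both of these events. Extend the initial word by $m_{K_1}$ nodes on each side, keeping its labels in $[-\log^2K,0]$. Each grid gap now has its complex $\mathcal B$ and its variable $T_{K_1}$ at scale $K_1$. These complexes all contain the large slices of the original forest. Here $L=K_1^{0.95}=o(K)$. We may also assume that no original node has two large descendants, since this fails with probability $o(1)$.

Take a shortcut, stopped at its first corner $y$ with label at most $-K$. Let $z$ be its position after its last move that is not a move of $\mathcal B$, or its starting point if there is no such move. Then $z$ lies in a large slice and has label in $(-L,L)$. Moreover, the word does not go lower between $z$ and one end of this slice. The slice reaches $-L$, since otherwise the rest of the path could neither leave it nor reach $-K$.

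So $z$ descends within this slice to level $-L$, at a cost of at most $2L$. There it meets the descent from one of the two gaps next to its initial ancestor. Going down that descent and up the descent from a grid gap $x$ costs at most $2\varepsilon K$. We have thus joined $x[-L]$ to $y$ in $\mathcal B$ at a cost of at most $(\kappa-\tau+2\varepsilon)K+2L$.

From $y$, continue with (\ref{lln}) at scales $K_1^{1/4}$ and $K_1$. We apply it in the forest extended by only $m_{K_1}/2$ nodes on each side, so that the path lies in the complex of $x$. Both extensions reach $-K_1$ w.o.p. The path arrives at $y[-K_1+1]=x[-K_1+1]$, at a cost of at most $\kappa(K_1-K)+o(K)$.

Altogether $T_{K_1}\leq\kappa K_1-\tau K/2$ at the gap $x$. The grid has boundedly many gaps, so by (\ref{kappa}) this has probability $o(1)$. This proves (\ref{short}).

\textit{Scaling limit.} Under $\Pp_n$, let $o$ be the vertex of label $0$ on the marked edge. Let $o^*$ be the origin, and put $H=d(o,o^*)$. We show that
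\begin{equation}
n^{-1/4}\,|d_Q(o,o^*)-\kappa H|\longrightarrow0
\label{two}
\end{equation}
in probability. The upper bound is (\ref{lln}) with $K'=n^{0.3}$ and $K=K'^{1/4}$.

For the lower bound, fix $\alpha,\tau>0$. There is $c_0>0$ such that the following three properties of $d$ hold with probability as close to one as we wish:
\begin{itemize}
\item $H\leq n^{1/4}/c_0$;
\item every ball of radius $\alpha n^{1/4}/2$ contains at least $c_0n$ vertices;
\item no vertex set of diameter at most $c_0n^{1/4}$ separates two vertices that are at distance at least $\alpha n^{1/4}/2$ from it.
\end{itemize}
All three follow from the convergence of the core. For the last one, recall that the Brownian sphere has no cut point, and that a path avoiding a point in the limit is approximated by core paths avoiding a neighbourhood of that point.

Fix $0<\delta<\min(\alpha,c_0/(2A+10))$ and let $K=\delta n^{1/4}$. Consider the boundedly many levels $a=-iK$ with
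$$\alpha n^{1/4}\leq-a\leq H-2\alpha n^{1/4}.$$
At such a level, the polygons around the origin are still unexplored in $\F_{a-K}$. By the second property, they hold at least $c_0n/4$ squares. So (iv) and (\ref{cond}) give, for every $E\in\F_{a-K}$,
\begin{equation}
\Pp_n(E\cap U)\leq Cn^{1/2}\,\Pp(E),
\label{transfer}
\end{equation}
where $U$ is the event that at least $c_0n/4$ squares remain unexplored.

We apply this to three events, each of which lies in $\F_{a-K}$.
\begin{itemize}
\item The frontier at $a$ has more than $MK^2$ nodes. By (i), its $\Pp$-probability is at most $1/(MK^2)$.
\item It has at most $MK^2$ nodes, and two slices between consecutive grid gaps of $F_a$ reach $a-K$. By (iii), its $\Pp$-probability is at most $C(M+1)\theta\,u(-a)$.
\item It has at most $MK^2$ nodes, and the linear forest obtained by cutting $F_a$ at some grid gap has a shortcut. By (\ref{short}), its $\Pp$-probability is $o(u(-a))$.
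\end{itemize}
Here $u(-a)=O(n^{-1/2})$. Take $M$ large and then $\theta$ small. By (\ref{transfer}), with $\Pp_n$-probability close to one, none of these events occurs at any of our levels.

Take a cheapest path from $o$ to $o^*$, and one of the levels $a$. Stop the path when it first reaches a label at most $a-K$. Keep the piece after its last visit to a vertex of a polygon explored in $\F_a$. This piece is a path in the cyclic forest $F_a$, starting on its initial word. The pieces for different levels are disjoint in time.

Suppose that the piece costs at most $(\kappa-\tau)K$. By (\ref{peierls}), it stays within core distance $AK+\log^2n$ of its starting point. The vertices of the initial word of $F_a$ separate $o$ from $o^*$, so they have diameter larger than $c_0n^{1/4}$. Each of them is within $2K$ of a grid gap, because their descents merge by level $a-K$. Hence some grid gap is at distance more than $(A+3)K$ from the start of the piece.

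The descent from that gap avoids the piece: it is too far away down to level $a-2K$, and too low afterwards. Cutting $F_a$ at a gap only undoes identifications along its descent. The piece is therefore a shortcut in the cut forest, which we have excluded.

Summing over the levels gives $d_Q(o,o^*)\geq(\kappa-\tau)H-4\alpha n^{1/4}$. This proves (\ref{two}). Together with (\ref{peierls}), it also shows that $\kappa\geq1/A>0$.

Given the filled core, the marked edge and the origin are uniform and independent. So (\ref{two}) holds for all but a vanishing fraction of such pairs. Every macroscopic ball of the core contains a positive fraction of the vertices, hence of the edges. Since $d_Q\leq d$, it follows that
$$n^{-1/4}\max_{x,y}|d_Q(x,y)-\kappa\,d(x,y)|\longrightarrow0$$
in probability, the maximum being over core vertices. The core converges to a multiple of the Brownian sphere, and all of $Q_n$ lies within $n^{0.24}$ of it. The Theorem follows. \textbf{QED}

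\textit{Liouville duality.} The dual branch of KPZ is expected to describe surfaces that touch at points \cite{dual,DS}. For solvable lattices this has been worked out in detail \cite{FSa,DG}. The usual substitution argument now applies to every interaction in the Theorem.

Allow each edge of a surface to carry, with weight $u$, another surface of the same kind, and so on recursively. The resulting generating function solves $\mathcal T(z)=Z\bigl(z(1+u\mathcal T)^2\bigr)$. Parametrically,
$$\mathcal T=Z(x),\qquad z=x\,\bigl(1+uZ(x)\bigr)^{-2}.$$
The derivative $dz/dx$ has the sign of $1-u(2xZ'-Z)$, and $2xZ'-Z$ increases to a finite value $1/u_c$ at $x=g_c$.

For $u<u_c$, the function $\mathcal T$ inherits the singular exponent $1-\gamma_{\rm str}=3/2$ of $Z$. For $u>u_c$ it has the square-root singularity of branched polymers. At $u=u_c$, the $3/2$-singularity of $Z$ gives $dz/dx\asymp(g_c-x)^{1/2}$, whence
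$$\mathcal T(z_c)-\mathcal T(z)\asymp(z_c-z)^{2/3}.$$
Thus $\gamma'_{\rm str}=1/3=1-4/\gamma'^2$, with $\gamma'=\sqrt6=4/\gamma$. The duality relation $(1-\gamma_{\rm str})(1-\gamma'_{\rm str})=1$ therefore holds throughout this class of models.

Our argument needs weak coupling and concerns the metric structure. It leaves open the extension to the whole noncritical phase, the convergence of conformal embeddings of these models, and universality in the presence of massless matter.

\begin{thebibliography}{99}
\bibitem{Pol} A. M. Polyakov, Phys. Lett. B \textbf{103}, 207 (1981).
\bibitem{KPZ} V. G. Knizhnik, A. M. Polyakov and A. B. Zamolodchikov, Mod. Phys. Lett. A \textbf{3}, 819 (1988).
\bibitem{DS} B. Duplantier and S. Sheffield, Phys. Rev. Lett. \textbf{102}, 150603 (2009); Invent. Math. \textbf{185}, 333 (2011).
\bibitem{Tut} W. T. Tutte, Canad. J. Math. \textbf{15}, 249 (1963).
\bibitem{LGM} J.-F. Le Gall, Ann. Probab. \textbf{41}, 2880 (2013); G. Miermont, Acta Math. \textbf{210}, 319 (2013).
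\bibitem{MS} J. Miller and S. Sheffield, Invent. Math. \textbf{219}, 75 (2020); Ann. Probab. \textbf{49}, 2732 (2021).
\bibitem{Mar} C. Marzouk, Random Struct. Algorithms \textbf{53}, 448 (2018); Ann. H. Lebesgue \textbf{5}, 317 (2022).
\bibitem{Kaz} V. A. Kazakov, Phys. Lett. A \textbf{119}, 140 (1986).
\bibitem{AMS} M. Albenque, L. M\'enard and G. Schaeffer, Trans. Amer. Math. Soc. \textbf{374}, 175 (2021).
\bibitem{HY} N. Holden and P. Yu, arXiv:2610.10505.
\bibitem{OAI} OpenAI, \textit{Canonical conformal limits of subcritical FK planar maps}, preprint (2026).
\bibitem{CLG} N. Curien and J.-F. Le Gall, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52}, 631 (2019).
\bibitem{Leh} T. Leh\'ericy, Electron. J. Probab. \textbf{27} (2022).
\bibitem{Mal} V. A. Malyshev, Russian Math. Surveys \textbf{54}, 685 (1999).
\bibitem{DHW} M. Drmota, E.-M. Hainzl and N. Wormald, \textit{Asymptotic normality of pattern occurrences in random maps}, preprint (2024).
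\bibitem{Bor} G. Borot, Ann. Inst. Henri Poincar\'e D \textbf{1}, 225 (2014).
\bibitem{BBG} G. Borot, J. Bouttier and E. Guitter, J. Phys. A \textbf{45}, 045002 (2012).
\bibitem{BFSS} C. Banderier, P. Flajolet, G. Schaeffer and M. Soria, Random Struct. Algorithms \textbf{19}, 194 (2001).
\bibitem{BG} J. Bouttier and E. Guitter, Commun. Math. Phys. \textbf{309}, 623 (2012).
\bibitem{FS} P. Flajolet and R. Sedgewick, \textit{Analytic Combinatorics} (Cambridge University Press, 2009), Chap. VI.
\bibitem{LGP} J.-F. Le Gall and F. Paulin, Geom. Funct. Anal. \textbf{18}, 893 (2008).
\bibitem{BDG} J. Bouttier, P. Di Francesco and E. Guitter, Electron. J. Combin. \textbf{11}, R69 (2004).
\bibitem{ADJ} L. Addario-Berry, L. Devroye and S. Janson, Ann. Probab. \textbf{41}, 1072 (2013).
\bibitem{dual} S. R. Das, A. Dhar, A. M. Sengupta and S. R. Wadia, Mod. Phys. Lett. A \textbf{5}, 1041 (1990); B. Durhuus, Nucl. Phys. B \textbf{426}, 203 (1994); I. R. Klebanov, Phys. Rev. D \textbf{51}, 1836 (1995).
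\bibitem{FSa} W. Fleurat and Z. Salvy, Electron. J. Probab. \textbf{29} (2024).
\bibitem{DG} B. Duplantier and E. Guitter, arXiv:2604.24180.
\end{thebibliography}
\end{document}
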